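\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{subsection}{section}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{exa}[subsection]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
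\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sPh}{\widehat{\sP}}
\newcommand{\Bh}{\widehat{B}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\cris}{_{\mathrm{crys}}}
\newcommand{\rig}{_{\mathrm{rig}}}
\newcommand{\rigc}{_{\mathrm{rig,c}}}
\newcommand{\conv}{_{\mathrm{conv}}}
\newcommand{\dR}{_{\mathrm{dR}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Om}{\Omega^{\bullet}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\riso}{\xrightarrow{\ \sim\ }}

\begin{document}

\title{Rigid cohomology as the image of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The crystalline cohomology of a singular proper scheme over a perfect field of
characteristic $p$ can have infinite dimension after inverting $p$. We prove that
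Frobenius nevertheless acts on it with finite rank: its image is rigid cohomology, and
its kernel is a complement. For odd $p$, the image of Frobenius on integral crystalline
cohomology is finitely generated. No hypothesis is made on the singularities. The main
step is to show that the de Rham cohomology of a tube is the same for all radii between
$|p|$ and $1$. This also extends the Monsky--Washnitzer construction to singular affine
schemes: their rigid cohomology is the de Rham cohomology of one explicit dagger algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\setcounter{subsection}{1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a perfect field $k$ of characteristic $p>0$, with Witt ring $W$, and put
$K=W[1/p]$. For every proper $k$-scheme $X$, there is a natural map
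\begin{equation}\label{fIota}
\iota : H^i\rig(X/K) \lra H^i\cris(X/W)_K,
\end{equation}
which commutes with the Frobenius endomorphisms $\varphi$. By a classical theorem of
Berthelot, it is bijective if $X$ is smooth \cite[Prop.~1.9]{Be97}. If $X$ is singular,
rigid cohomology is still finite dimensional \cite{GK02}, but the target of $\iota$ need
not be, even for the dual numbers (Example \ref{ssDual}). The integral groups have
further pathologies. Berthelot and Ogus found torsion in degree $0$
\cite[A.2]{BO83}, and Bhatt showed that a projective variety with ordinary double points
has infinitely generated crystalline cohomology \cite{Bh14}.

The known relation between the two theories in the singular case involves a limit.
Suppose that $X$ is closed in a smooth $k$-scheme, and let $X^{(m)}$ be the thickening
cut out by the $p^m$-th powers of its equations. Berthelot constructs an isomorphism
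\begin{equation}\label{fLimit}
\RR\Gamma\rig(X/K) \riso \RR\varprojlim_m \RR\Gamma\cris(X^{(m)}/W)_K
\end{equation}
\cite[Th.~4.7]{Be12}, from which he derives a description of rigid cohomology by
de Rham--Witt complexes. Related limits occur in the work of Ogus \cite{Og90} and
Crew \cite{Cr04}. Such a statement leaves open how rigid cohomology is related to any
single term of the system.

The purpose of this article is to show that the first term suffices. Our main result
(Theorem \ref{ssMain}) is that, for every proper $k$-scheme $X$, the map $\iota$ is
injective and gives identifications
\begin{gather}
H^i\rig(X/K) = \varphi\bigl(H^i\cris(X/W)_K\bigr), \label{fImage}\\
H^i\cris(X/W)_K = H^i\rig(X/K)\oplus\Ker(\varphi). \label{fSplit}
\end{gather}
Thus one application of Frobenius removes the whole difference between the two theories,
however singular $X$ is. There is also an integral statement (Theorem \ref{ssFinite}):
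if $p\neq 2$, then
\begin{equation}\label{fFinite}
\varphi\bigl(H^i\cris(X/W)\bigr)\ \text{ is a finitely generated $W$-module.}
\end{equation}
This module is functorial in $X$, and is a lattice in rigid cohomology modulo its
torsion. In particular, the torsion of crystalline cohomology is killed by Frobenius, up
to a module of finite length.

These results come from a theorem on tubes. Let $f_1,\ldots,f_c\in W[x_1,\ldots,x_n]$ be
arbitrary polynomials, and let $X\subset\A^n_k$ be the scheme of their common zeros. The
tube of $X$ is the part of the closed unit polydisc where $\max_j|f_j|<1$. Theorem
\ref{ssTube} says that its de Rham cohomology, with coefficients in any isocrystal, is
unchanged by restriction to the germ of the subset $\max_j|f_j|\le\rho$, for any $\rho$
with $|p|\le\rho<1$. The bound $|p|$ is optimal. For $\rho=|p|$, we obtain
\begin{equation}\label{fMW}
H^i\rig(X/K)\riso H^i\dR\bigl(K\langle x_1,\ldots,x_n,y_1,\ldots,y_c\rangle^\dagger/
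(f_1-py_1,\ldots,f_c-py_c)\bigr).
\end{equation}
For smooth $X$, the use of one dagger algebra goes back to Monsky and Washnitzer
\cite{MW68}. For singular $X$, Grosse-Kl\"onne \cite{GK00} uses the whole tube, and
Corti\~nas, Cuntz, Meyer and Tamme \cite{CCMT} use a homotopy limit over a sequence of
dagger algebras, of which the one in \eqref{fMW} is the first.

The proof of Theorem \ref{ssTube} has two steps. First, the cohomology does not vary with
$\rho$ when $\rho$ is close enough to $1$. Here we apply de Jong's alterations to tubes,
following the method of Grosse-Kl\"onne \cite{GK02}; for homotopy types, finiteness
results of the same kind are due to Hrushovski and Loeser \cite{HL16}. This step gives no
bound on $\rho$. Second, a lifting of Frobenius identifies the cohomology at radius
$\rho$ with the cohomology at radius $\rho^{1/p}$, provided that $\rho\ge|p|$. This adapts
the homotopy argument by which Monsky and Washnitzer prove that Frobenius is bijective. A
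jump at one radius between $|p|$ and $1$ would therefore be repeated at radii tending to
$1$, which the first step forbids. The idea of using Frobenius to propagate a property
from one radius to another is Dwork's.
\medskip

The article is organized as follows. Section \ref{sNear} carries out the first step, and
section \ref{sRadius} the second one, which leads to Theorem \ref{ssTube} and to
\eqref{fMW}. In section \ref{sComp}, we factor the Frobenius of a divided power envelope
through the algebras of two tubes of different radii, and we deduce \eqref{fImage} and
\eqref{fSplit}, as well as their analogues with compact supports. Section \ref{sFinite}
proves \eqref{fFinite} by a compactness argument. In section \ref{sLimit}, we return to
\eqref{fLimit} and to de Rham--Witt complexes, give an example, and indicate what our
method does not settle.
\medskip

\noindent\textbf{General conventions}

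1) We write $\sigma$ for the Frobenius of $W$ and $K$, and $v$ for the valuation on any
valued extension of $K$, with $v(p)=1$. A subscript $K$ means tensor product with $K$,
and a hat means $p$-adic completion. Schemes over $k$ are separated and of finite type.

2) Analytic spaces are Berkovich spaces \cite{Bk90}, and sheaves live on their underlying
locally compact spaces. The spaces that occur are good, Hausdorff, paracompact and
strictly analytic, and the associated rigid spaces are smooth. Their coherent cohomology
is that of the associated rigid spaces.

3) The restriction $\sG|_S$ of a sheaf to a subset $S$ is its topological inverse image.
A complex is called \emph{locally constant} if its cohomology sheaves are; no finiteness
is required of the stalks.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tubes of radius close to one}\label{sNear}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

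We encode the cohomology of the tubes of all radii in a complex of sheaves on an
interval. The result of this section is that this complex is locally constant near the
end of the interval which corresponds to the radius $1$.

\subsection{}\label{ssGerms}
Let $M$ be an analytic space, $S\subset M$ a locally closed subset, and $E$ a vector
bundle with integrable connection on a neighbourhood of $S$. We put
\[
\RR\Gamma\dR(S,E)=\RR\Gamma\bigl(S,(E\otimes\Om_M)|_S\bigr).
\]
This depends on the germ of $M$ along $S$. The cohomology of a compact subset is the
direct limit of that of its neighbourhoods. So, if $S$ is compact and has a fundamental
system of affinoid neighbourhoods $V$, Tate's acyclicity theorem gives
\begin{equation}\label{fGerm}
\RR\Gamma\dR(S,E)=\varinjlim_V\,\Gamma(V,E\otimes\Om_V).
\end{equation}
We will freely use base change for proper maps of locally compact spaces. For
$D\subset\A^{1,\an}$, we denote by $S\times D$ the set of points of $M\times\A^{1,\an}$
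whose projections lie in $S$ and $D$.

\begin{lem}\label{ssPoincare}
Assume that $S$ is compact, and let $t$ be the coordinate of $\A^1$.

\textup{(i)} If $D$ is a closed disc with a rational centre, the pull-back
$\RR\Gamma\dR(S,E)\to\RR\Gamma\dR(S\times D,E)$ is an isomorphism.

\textup{(ii)} If $D=\{v(t)=q\}$ with $q$ real, the forms $1$ and $dt/t$ define an
isomorphism
$\RR\Gamma\dR(S,E)\oplus\RR\Gamma\dR(S,E)[-1]\to\RR\Gamma\dR(S\times D,E)$.
\end{lem}

\begin{proof}
By proper base change for $S\times D\to S$, we may assume that $S$ is a point. Then
$S\times D$ has a fundamental system of neighbourhoods $V\times D'$, where $V$ is
affinoid and $D'$ is a closed disc, resp.\ a closed annulus. In case (i), we translate
$D$ so that its centre is $0$. Forms on $V\times D'$ are power series, resp.\ Laurent
series, in $t$. Integrating term by term with respect to $t$, and omitting the term in
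$dt/t$, gives series which converge after an arbitrarily small shrinking of $D'$. This
defines the required homotopy on the direct limit \eqref{fGerm}.
\end{proof}

\subsection{}\label{ssSetup}
Until the end of section \ref{sRadius}, we fix
\[
A=W[x_1,\ldots,x_n],\qquad J=(p,f_1,\ldots,f_c)\subset A,\qquad X=\Spec A/J .
\]
Let $\B\subset\P^{n,\an}_K$ be the closed unit polydisc. The continuous function
\[
w=\min\bigl(1,v(f_1),\ldots,v(f_c)\bigr):\B\lra[0,1]
\]
depends only on $J$. For $0<\eps\le1$, put
\[
T=\{w>0\},\qquad T_\eps=\{w\ge\eps\}.
\]
Thus $T$ is the tube of $X$, and $T_\eps$ is the closed tube of radius $|p|^\eps$. We
regard them as subsets of an ambient space $P$, for which we allow two choices:

a) in the \emph{convergent case}, $P=\B$, and ``isocrystal'' means convergent isocrystal
on $X$;

b) in the \emph{overconvergent case}, $P=\P^{n,\an}_K$, and ``isocrystal'' means
overconvergent isocrystal on $X$.

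In both cases, an isocrystal gives a vector bundle with integrable connection $E$ on a
neighbourhood of $T$ in $P$. It also gives a horizontal \emph{Taylor isomorphism}
$\pr_2^*E\simeq\pr_1^*E$, defined on a neighbourhood of the tube of the diagonal copy of
$X$ in $P\times P$, and equal to the identity on the diagonal of $P$ \cite[\S 2]{Be96}.
We use no other property of isocrystals. The complex $\RR\Gamma\dR(T,E)$ computes the
convergent cohomology of $E$ in case a), and its rigid cohomology in case b) (see
\cite{LS11}, and \cite[\S 5]{GK00} for constant coefficients).

The map $w:T\to\,]0,1]$ is proper. Our object of study is the complex of sheaves on
$]0,1]$
\begin{equation}\label{fDefF}
\sF(E)=\RR w_*\bigl((E\otimes\Om_P)|_T\bigr).
\end{equation}

\subsection{}\label{ssAlter}
Let $\sI\subset\sO_{\P^n_W}$ be the ideal of the schematic closure of $X$, and $\sH$ the
ideal of the hyperplane at infinity of the special fibre. Both contain $p$. We apply
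de Jong's theorem \cite[Th.~6.5]{dJ96} to the blow-up of $\sI\sH$. It provides a finite
extension $L/K$, a projective strictly semistable $\sO_L$-scheme $\sY$, and an alteration
$\pi:\sY\to\P^n_W$ such that $\sI\sO_\sY$ and $\sH\sO_\sY$ are invertible. In the
convergent case, we replace $\sY$ by $\pi^{-1}(\A^n_W)$.

Let $Y$ be the generic fibre of the $p$-adic completion of $\sY$. It is the inverse image
of $P$ in $\sY_K^{\an}$, so we have a proper map $\pi:Y\to P$. Let $\varpi$ be a
uniformizer of $L$, and let $Y_i$ ($i\in\Lambda$) be the components of the special fibre
of $\sY$. The valuations of local equations of the $Y_i$ define a continuous map
\[
\tau:Y\lra\Delta=\Bigl\{(q_i)\in[0,\infty[^{\Lambda}\ \Big|\ \sum_i q_i=v(\varpi)\Bigr\}.
\]
The ideals $\sI\sO_\sY$ and $\sH\sO_\sY$ define divisors $\sum a_iY_i$ and $\sum b_iY_i$,
with $a_i,b_i\ge0$. Let $\ell(q)=\sum a_iq_i$, let $\Delta'$ be the closed face of
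$\Delta$ where $\sum b_iq_i=0$, and let $\Sigma=\Delta'\cap\{\ell>0\}$. Then $\Sigma$ is
a union of open faces, and
\begin{equation}\label{fTau}
\pi^{-1}(T)=\tau^{-1}(\Sigma),\qquad w\circ\pi=\ell\circ\tau\ \text{ on this set.}
\end{equation}

\begin{lem}\label{ssTrace}
Let $E$ be a vector bundle with integrable connection on an open subset $V\subset P$. In
the derived category of sheaves of $K$-vector spaces on $V$, the complex $E\otimes\Om_P$
is a direct summand of $\RR\pi_*(\pi^*E\otimes\Om_Y)$.
\end{lem}

\begin{proof}
Let $\sD$ be the sheaf of algebraic differential operators on $\P^n_K$, and $\omega$ the
canonical sheaf, viewed as a right $\sD$-module. Since $\sY_K\to\P^n_K$ is a proper
morphism of smooth varieties of the same dimension, there is a trace morphism
$\pi_+\omega_{\sY_K}\to\omega$, and, by duality, a morphism in the opposite direction
\cite[2.7]{HTT}. (In the convergent case, read $\A^n_K$ for $\P^n_K$.) The composite
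endomorphism of $\omega$ is a scalar. It is non-zero, as one sees over the dense open
subset where $\pi$ is finite \'etale. Hence $\omega$ is a direct summand of
$\pi_+\omega_{\sY_K}$.

Let $\rho:V\to\P^n_K$ be the natural flat morphism of ringed spaces, and consider the
functor
\[
\sM\longmapsto\rho^{-1}\sM\otimes^{\mathbf L}_{\rho^{-1}\sD}E\,[-n].
\]
The resolution $\Om\otimes\sD[n]$ of $\omega$ shows that it sends $\omega$ to
$E\otimes\Om_P$. The same resolution on $\sY_K$ gives
\[
\pi_+\omega_{\sY_K}=\RR\pi_*\bigl(\Om_{\sY_K}\otimes_{\pi^{-1}\sO}\pi^{-1}\sD\bigr)[n].
\]
So there is a natural morphism from the image of $\pi_+\omega_{\sY_K}$ under our functor
to $\RR\pi_*(\pi^*E\otimes\Om_Y)$. On the graded pieces of the filtration by the degree of
forms, it is the base change morphism
\[
\rho^*\RR\pi_*\Omega^j_{\sY_K}\otimes E\lra\RR\pi_*(\Omega^j_Y\otimes\pi^*E),
\]
which is an isomorphism by the relative GAGA theorem \cite{Ko74}.
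\end{proof}

\begin{lem}\label{ssFaces}
For every isocrystal $E$, the complex
$\sG=\RR\tau_*\bigl((\pi^*E\otimes\Om_Y)|_{\tau^{-1}(\Sigma)}\bigr)$ is locally constant
on each open face of $\Delta$ contained in $\Sigma$.
\end{lem}

\begin{proof}
By a \emph{chart}, we mean an affine open subset $\sY'\subset\sY$ with an \'etale morphism
\[
\sY'\lra\Spec\sO_L[t_0,\ldots,t_n]/(t_0\cdots t_r-\varpi),
\]
such that $t_0,\ldots,t_r$ are equations of $r+1$ of the $Y_i$, and the other $Y_i$ do not
meet $\sY'$. Finitely many charts cover the special fibre, and their intersections are
again charts. Their generic fibres $Y'$ are affinoid, hence closed in $Y$. By Tate's
theorem, applied to affinoid neighbourhoods of the points of $Y$, the complex $\Om_Y$ has
a finite \v{C}ech resolution by direct images of the complexes $\Om_{Y'}$. Locally
constant complexes on an open face are stable under cones. We may therefore replace $\sY$
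by a chart, and $Y$ by its generic fibre.

Let $\Theta\subset\Sigma$ be an open face with $\tau^{-1}(\Theta)\neq\emptyset$. After
renumbering, $\tau^{-1}(\Theta)$ is defined by $v(t_i)>0$ for $0\le i\le s$ and $v(t_i)=0$
for $s<i\le r$. The closed subscheme $Z=V(t_0,\ldots,t_s)$ is \'etale over the affine
space with coordinates $t_{s+1},\ldots,t_n$ over the residue field of $L$. Let
$\mathfrak U$ be its \'etale lifting over $\Spf\sO_L\langle t_{s+1},\ldots,t_n\rangle$,
with generic fibre $U$. By uniqueness of \'etale liftings, the completion of $\sY$ along
$Z$ is the formal spectrum of
\[
\sO(\mathfrak U)[[t_0,\ldots,t_s]]/(t_0\cdots t_r-\varpi).
\]
The tube of $Z$, which is open in $Y$, is the generic fibre of this completion.
Eliminating $t_0$, we identify it with the open subset of $U\times\G_m^{s,\an}$ defined by
\[
v(t_1)>0,\ \ldots,\ v(t_s)>0,\qquad v(t_1)+\cdots+v(t_r)<v(\varpi).
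\]
Let $U_0\subset U$ be the compact subset where $v(t_i)=0$ for $s<i\le r$. For
$q\in\Theta$, we then have
\begin{equation}\label{fFibre}
\tau^{-1}(q)=U_0\times\{v(t_1)=q_1\}\times\cdots\times\{v(t_s)=q_s\}.
\end{equation}

As $\mathfrak U$ is affine, the morphism $\pi|_Z$ lifts to $g:\mathfrak U\to\P^n_W$. Since
$\Theta\subset\Sigma$, the open subset of $Z$ where $t_{s+1}\cdots t_r\ne0$ is mapped into
$X$, so that $g(U_0)\subset T$. Let $\pr$ be the projection to $U$. The morphisms $\pi$
and $g\circ\pr$ agree on $Z$. Hence the pair $(\pi,g\circ\pr)$ maps $\tau^{-1}(\Theta)$
into the tube of the diagonal copy of $X$, and the Taylor isomorphism identifies $\pi^*E$
with $\pr^*g^*E$ near $\tau^{-1}(\Theta)$. Pull-back and product with the forms $dt_i/t_i$
thus define a morphism to $\sG|_\Theta$ from the constant complex with value
\[
\RR\Gamma\dR(U_0,g^*E)\otimes_K{\textstyle\bigwedge^{\bullet}}
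\Bigl(\bigoplus_{i=1}^sK\,dt_i/t_i\Bigr).
\]
By \eqref{fFibre} and Lemma \ref{ssPoincare} (ii), it is an isomorphism on every stalk.
\end{proof}

\begin{prop}\label{ssNearOne}
There is a number $\eps_0\in\,]0,1]$, depending only on $J$, such that $\sF(E)$ is locally
constant on $]0,\eps_0[$ for every isocrystal $E$.
\end{prop}

\begin{proof}
Let $\Delta_0$ and $\Delta_+$ be the faces of $\Delta'$ spanned by the vertices where
$\ell=0$ and where $\ell>0$ respectively. Choose $\eps_0\in\,]0,1]$ such that
$\ell\ge\eps_0$ on $\Delta_+$. The map
\[
\Delta_0\times\Delta_+\times\,]0,\eps_0[\ \lra\ \Sigma\cap\{\ell<\eps_0\},\qquad
(a,b,t)\longmapsto\Bigl(1-\frac t{\ell(b)}\Bigr)a+\frac t{\ell(b)}\,b,
\]
is a homeomorphism, under which $\ell$ becomes the last projection. For fixed $(a,b)$, it
sends $]0,\eps_0[$ into a single open face. By Lemma \ref{ssFaces}, $\sG$ is locally
constant along these segments, so it is the inverse image of a complex on the compact
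space $\Delta_0\times\Delta_+$ \cite[Prop.~2.7.8]{KS90}. By proper base change,
$\RR\ell_*\sG$ is locally constant on $]0,\eps_0[$. Finally, Lemma \ref{ssTrace} and
\eqref{fTau} show that $\sF(E)$ is a direct summand of $\RR\ell_*\sG$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Independence of the radius}\label{sRadius}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The number $\eps_0$ found above comes from an alteration, over which we have no control.
We now use Frobenius to replace it by $1$.

\subsection{}\label{ssFrob}
Let $F$ be the $\sigma$-semilinear endomorphism of $A$ given by $x_i\mapsto x_i^p$. It
induces a finite endomorphism of $P$, with $F^{-1}(\B)=\B$. If $E$ is an isocrystal, so
is $F^*E$. For $f\in A$, we have $F(f)\equiv f^p \bmod p$, hence
$\min(1,v(F(f)))=\min(1,p\,v(f))$ on $\B$. Therefore
\[
w\circ F=\mu\circ w,\qquad\text{where }\ \mu(t)=\min(1,pt).
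\]
In particular $F^{-1}(T)=T$, and pull-back of forms defines a morphism
\begin{equation}\label{fFrob}
F^*:\sF(E)\lra\RR\mu_*\sF(F^*E).
\end{equation}

\begin{prop}\label{ssDescent}
The morphism \eqref{fFrob} is an isomorphism.
\end{prop}

\begin{proof}
Let $t\in\,]0,1]$, $S=w^{-1}(t)$ and $S'=F^{-1}(S)$. The stalk of \eqref{fFrob} at $t$ is
the map
\begin{equation}\label{fStalk}
\RR\Gamma\dR(S,E)\lra\RR\Gamma\dR(S',F^*E).
\end{equation}
We may extend scalars to $K(\zeta_p)$, extending $\sigma$ so that it fixes the $p$-th
roots of unity. The group $G$ of $n$-tuples of $p$-th roots of unity acts on $P$ by
multiplication of the coordinates, and $F\circ\zeta=F$ for $\zeta\in G$. Near $\B$, the
sheaf $F_*\Omega^j_P$ is free on the forms $x^a\,dx_I$, with $0\le a_i<p$ and $|I|=j$.
These are eigenvectors for $G$, and the invariant ones are the forms $p^{-j}F^*(dx_I)$.
Thus $\Om_P=(F_*\Om_P)^G$. It follows that \eqref{fStalk} identifies $H^*\dR(S,E)$ with
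the $G$-invariants in $H^*\dR(S',F^*E)$. It remains to show that $G$ acts trivially on
this space.

The group $G$ is contained in the closed polydisc
\[
\Gamma=\{\lambda\in\G_m^{n,\an}\ |\ v(\lambda_i-1)\ge1/(p-1)\ \text{for all }i\}.
\]
The map $a(x,\lambda)=(\lambda_ix_i)_i$ is defined on a neighbourhood of $P\times\Gamma$
in $P\times\G_m^{n,\an}$, with values in $P$. On $\B\times\Gamma$, we have for all
$f\in A$
\[
v\bigl(f(\lambda x)-f(x)\bigr)\ \ge\ \frac1{p-1}\ >\ \frac1p .
\]
As $S'$ is defined in $\B$ by the equation $\min(w,1/p)=t/p$, we conclude that $a$ maps
$S'\times\Gamma$ into $S'$. Moreover, if $\pr$ is the projection to $P$, the pair
$(F\circ a,F\circ\pr)$ maps $S'\times\Gamma$ into the tube of the diagonal copy of $X$.
The Taylor isomorphism of $E$ then identifies $a^*F^*E$ with $\pr^*F^*E$ near
$S'\times\Gamma$, and we get two maps
\[
a^*,\ \pr^*:H^*\dR(S',F^*E)\lra H^*\dR(S'\times\Gamma,\pr^*F^*E).
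\]
For $\zeta\in G$, let $e_\zeta$ be the restriction to $\lambda=\zeta$. The map $\pr^*$ is
bijective by Lemma \ref{ssPoincare} (i), and each $e_\zeta$ is a left inverse to it. So
$e_\zeta=e_1$. On the locus $\lambda=\zeta$, the maps $F\circ a$ and $F\circ\pr$ coincide,
and the Taylor isomorphism is the identity. Hence $e_\zeta\circ a^*$ is the action of
$\zeta$, which is therefore equal to the action of $1$.
\end{proof}

\begin{thm}\label{ssTube}
In both the convergent and the overconvergent case, and for every isocrystal $E$ on $X$,
the following hold.

\textup{(i)} The complex $\sF(E)$ is locally constant on $]0,1[$.

\textup{(ii)} For $0<\eps\le1$, the restriction
$\RR\Gamma\dR(T,E)\to\RR\Gamma\dR(T_\eps,E)$ is an isomorphism.
\end{thm}

\begin{proof}
Choose $m$ with $p^{-m}\le\eps_0$. By Proposition \ref{ssDescent}, $\sF(E)$ is isomorphic
to the direct image of $\sF(F^{m*}E)$ under the $m$-th iterate $t\mapsto\min(1,p^mt)$ of
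$\mu$. The inverse image of $]0,1[$ under this map is $]0,p^{-m}[$, and it is mapped
homeomorphically onto $]0,1[$. As $\eps_0$ does not depend on the isocrystal, (i) follows
from Proposition \ref{ssNearOne}.

The fibre of the map in (ii) is the cohomology of $]0,\eps]$ with values in the extension
by zero of $\sF(E)|_{]0,\eps[}$. By (i), the cohomology sheaves of the latter are
constant. The cohomology of $]0,\eps]$ relative to its end point vanishes for all constant
coefficients, which proves (ii).
\end{proof}

\begin{cor}\label{ssMW}
Let $R=K\langle x_1,\ldots,x_n,y_1,\ldots,y_c\rangle^\dagger/(f_1-py_1,\ldots,f_c-py_c)$.
For every overconvergent isocrystal $E$ on $X$, restriction defines an isomorphism
\[
\RR\Gamma\rig(X/K,E)\riso E_R\otimes_A\Om_{A/W},
\]
where $E_R$ is the $R$-module of germs of sections of $E$ along $T_1$. In particular,
\eqref{fMW} holds.
\end{cor}

\begin{proof}
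We are in the overconvergent case. The affinoids defined by $v(x_i)\ge-\delta$ and
$v(f_j)\ge1-\delta$, for rational $\delta>0$, form a fundamental system of neighbourhoods
of $T_1$. The direct limit of their algebras is $R$. So the corollary follows from
\eqref{fGerm} and Theorem \ref{ssTube} (ii) with $\eps=1$.
\end{proof}

\begin{rmk}\label{ssSharp}
(i) The range of radii cannot be enlarged. For $p$ odd and $f=x^2-p$, the scheme $X$ is a
thick point. But, for $\eps>1$, the set $\{v(f)\ge\eps\}$ has two geometric connected
components, so its $H^0$ has dimension $2$.

(ii) The theorem is not explained by an absence of critical values. If $N>2p$ is prime to
$p$, the polynomial $x^p+x^N$ has critical values of valuation $p/(N-p)\in\,]0,1[$.

(iii) Theorem \ref{ssTube} (i) also applies at the other end of the interval. In the
overconvergent case, it shows that the cohomology of $\RR w_*(\Om_P|_\B)$ on $[0,1[$ is
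its stalk at $0$. That is, the rigid cohomology of $\A^n_k\setminus X$ is the de Rham
cohomology of the subset of $\B$ where $\max_j|f_j|>|p|$.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Crystalline cohomology and the image of Frobenius}\label{sComp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Divided power envelopes are not noetherian, and they may have $p$-torsion. We relate them
to tubes through some subalgebras of finite type. These are variants of the algebras used
in \cite[proof of Prop.~4.5]{Be12}, and they have the advantage of being functorial. From
now on, only the convergent case of Theorem \ref{ssTube} is used.

\subsection{}\label{ssBm}
With the notation of \ref{ssSetup}, let $\sP$ be the divided power envelope of $J$ in $A$,
compatible with the divided powers of $p$. Let $\Jb\subset\sP$ be its PD-ideal, and
$\gamma_i$ the divided powers. We have $\sP_K=A_K$. The endomorphism $F$ preserves $J$, so
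it extends to a PD-endomorphism $\varphi$ of $\sP$.

For $m\ge1$, let $B_m\subset\sP$ be the $A$-subalgebra generated by the elements
$\gamma_i(f)$, with $f\in J$ and $i\le p^m$. It is functorial in $(A,J)$. It is stable
under the connection of $\sP$, because $\nabla\gamma_i(f)=\gamma_{i-1}(f)\,df$. We put
\[
\eps_m=\frac{v(p^m!)}{p^m}=\frac{1-p^{-m}}{p-1},
\]
so that $0<\eps_1<\eps_2<1$.

\begin{lem}\label{ssFactor}
\textup{(i)} The $A$-algebra $B_m$ is of finite type, and $\Bh_{m,K}$ is the affinoid
algebra of $T_{\eps_m}$.

\textup{(ii)} We have $\varphi(\sP)\subset B_1$. Moreover,
$\varphi(\Jb^{[h]})\subset p^NB_1$ whenever $N\le h(p-2)/(p-1)$.
\end{lem}

\begin{proof}
The formulas for $\gamma_i(f+g)$ and $\gamma_i(af)$, together with $\gamma_i(p)=p^i/i!$,
show that $B_m$ is generated by the $\gamma_i(f_j)$ with $i\le p^m$. So $B_m$ is
noetherian, and its $p$-power torsion is bounded. The quotient by this torsion is the
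$A$-subalgebra of $A_K$ generated by the $f_j^i/i!$. Hence $\Bh_{m,K}$ is the algebra of
the Weierstrass domain defined in $\B$ by $v(f_j)\ge v(i!)/i$ for $1\le i\le p^m$. If
$s(i)$ is the sum of the $p$-adic digits of $i$, then $v(i!)/i=(1-s(i)/i)/(p-1)$, which is
largest for $i=p^m$. This proves (i).

For $f\in J$, write $F(f)=f^p+pg$ with $g\in A$. In $\sP$, this element is equal to $pb$,
where $b=(p-1)!\,\gamma_p(f)+g\in B_1$. Thus
\[
\varphi(\gamma_i(f))=\gamma_i(pb)=(p^i/i!)\,b^i .
\]
It follows that $\varphi(\sP)\subset B_1$ and $\varphi(\Jb)\subset pB_1$. The same formula
now shows that $\varphi(\gamma_i(y))\in(p^i/i!)B_1$ for every $y\in\Jb$. As
$v(p^i/i!)\ge i(p-2)/(p-1)$, we get the last assertion.
\end{proof}

\subsection{}\label{ssCech}
Let now $X$ be any $k$-scheme. Choose a finite covering by affine open subsets $U_\alpha$,
and closed immersions of the $U_\alpha$ into affine spaces over $W$. Each intersection
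$U_{\alpha_0}\cap\cdots\cap U_{\alpha_j}$, for $\alpha_0<\cdots<\alpha_j$, is closed in
the product of the corresponding affine spaces. It thus defines a pair $(A,J)$, to which
we attach the algebras with connection
\[
\sO(T)\lra\Bh_{1,K}\lra\varinjlim_{\eps<\eps_2}\sO(T_\eps)\lra\Bh_{2,K}\lra\sPh_K .
\]
Here $\eps$ is rational, and $\sO(T_\eps)$ is the affinoid algebra. These algebras, their
Frobenius endomorphisms, and the maps between them are compatible with the projections
between the products. So we can form their de Rham complexes, and then the total complexes
of the resulting \v{C}ech double complexes. We obtain bounded complexes
\begin{equation}\label{fChain}
\sC\conv\lra\sC_{1,K}\lra\sC^\dagger\lra\sC_{2,K}\lra\sC_K,
\end{equation}
where $\sC_1$, $\sC_2$ and $\sC$ are built from $\Bh_1$, $\Bh_2$ and $\sPh$. All the maps
commute with the Frobenius endomorphisms, which we denote by $\varphi$.

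The complex $\sC$ computes $H^*\cris(X/W)$ with its Frobenius action
(\cite[Th.~7.1, Th.~7.23]{BO78}; see \cite[3.1]{Be12} for the \v{C}ech form). As the tubes
$T$ are quasi-Stein, $\sC\conv$ computes the convergent cohomology $H^*\conv(X/K)$, which
is $H^*\rig(X/K)$ if $X$ is proper \cite[4.1]{Be12}. The composite of the maps
\eqref{fChain} induces the natural map
\[
\iota:H^i\conv(X/K)\lra H^i\cris(X/W)_K .
\]
Finally, Lemma \ref{ssFactor} (ii) shows that the Frobenius of $\sC$ factors as
\begin{equation}\label{fFactor}
\sC\xrightarrow{\ \alpha\ }\sC_1\xrightarrow{\ u\ }\sC_2\lra\sC,
\end{equation}
where $\alpha$ is $\sigma$-semilinear, and the other two maps come from the inclusions
$B_1\subset B_2\subset\sP$.

\begin{thm}\label{ssMain}
Let $X$ be a separated $k$-scheme of finite type, and let $i\ge0$. The map $\iota$ is
injective, its image is the image of $\varphi$, and
\[
H^i\cris(X/W)_K=\iota\bigl(H^i\conv(X/K)\bigr)\oplus\Ker(\varphi).
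\]
In particular, if $X$ is proper, $\varphi$ has finite rank on $H^i\cris(X/W)_K$, and
$\iota$ is a functorial isomorphism
\[
H^i\rig(X/K)\riso\varphi\bigl(H^i\cris(X/W)_K\bigr).
\]
\end{thm}

\begin{proof}
For each pair $(A,J)$, the affinoids $T_\eps$ with $\eps<\eps_2$ form a fundamental system
of neighbourhoods of $T_{\eps_2}$ in $\B$. By \eqref{fGerm} and Theorem \ref{ssTube} (ii),
applied to each intersection of the covering, the map $e:\sC\conv\to\sC^\dagger$ is a
quasi-isomorphism. Let
\[
\psi:H^i\cris(X/W)_K\lra H^i\conv(X/K)
\]
be induced by $\sC_K\xrightarrow{\alpha}\sC_{1,K}\to\sC^\dagger$, followed by the inverse
of $H^i(e)$. By \eqref{fFactor}, we have $\iota\circ\psi=\varphi$. The composite
$\sC\conv\to\sC_K\xrightarrow{\alpha}\sC_{1,K}\to\sC^\dagger$ is $e\circ\varphi$, so we
also have $\psi\circ\iota=\varphi$.

Taking cohomology on $]0,1]$ in Proposition \ref{ssDescent}, we see that $\varphi$ is a
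quasi-isomorphism of the de Rham complex of each tube $T$. So it is bijective on
$H^i\conv(X/K)$, and $\varphi^{-1}\circ\psi$ is a retraction of $\iota$. Hence $\iota$ is
injective, $\psi$ is surjective, and $H^i\cris(X/W)_K=\Img(\iota)\oplus\Ker(\psi)$. The
relation $\iota\circ\psi=\varphi$ then gives $\Img(\varphi)=\Img(\iota)$ and
$\Ker(\varphi)=\Ker(\psi)$. The finite dimensionality of $H^i\rig(X/K)$ is proved in
\cite[Cor.~B]{GK02}.
\end{proof}

\begin{cor}\label{ssSupports}
Let $X$ be a proper $k$-scheme, $Z\subset X$ a closed subscheme, and $U=X\setminus Z$. Let
$H^i\cris(X,Z)$ be the cohomology of the fibre of
$\RR\Gamma\cris(X/W)\to\RR\Gamma\cris(Z/W)$. Then
\[
H^i\rigc(U/K)\riso\varphi\bigl(H^i\cris(X,Z)_K\bigr),
\]
and $\Ker(\varphi)$ is a complement to this subspace. If $k$ has $p^a$ elements, then
$\varphi^a$ is a linear operator of finite rank, and the zeta function of $U$ is
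\[
Z(U,t)=\prod_i\det\bigl(1-t\varphi^a\ \big|\ H^i\cris(X,Z)_K\bigr)^{(-1)^{i+1}}.
\]
\end{cor}

\begin{proof}
Use for $Z$ the covering and the embeddings induced by those of $X$. All the maps in
\eqref{fChain} and \eqref{fFactor} commute with restriction to $Z$. So we may replace each
complex by the total complex of its restriction map. Then $\sC\conv$ computes
$H^*\rigc(U/K)$ \cite[\S 5]{Be12}, and $e$ and the Frobenius of $\sC\conv$ are still
quasi-isomorphisms. The proof of the theorem applies without change. The last assertion
follows from the trace formula in rigid cohomology \cite{ELS93}.
\end{proof}

\begin{rmk}\label{ssCoeff}
Proposition \ref{ssDescent} and Theorem \ref{ssTube} allow coefficients. So the proof of
Theorem \ref{ssMain} also applies to a convergent $F$-isocrystal $E$ on $X$, if $\sC_K$ is
formed with the modules $\Gamma(T_{\eps_1},E)\otimes_{\Bh_1}\sPh$. The cohomology of this
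complex is the direct sum of $H^*\conv(X/K,E)$ and of the kernel of Frobenius.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finiteness over the Witt vectors}\label{sFinite}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the notation of \ref{ssCech}, and we assume that $X$ is proper. We pass from $K$
to $W$ by an argument in the style of the finiteness theorems of Cartan--Serre and Kiehl.
It uses one property of each of the maps $u$ and $\alpha$ in \eqref{fFactor}. Since the
rings $\Bh_1$ and $\Bh_2$ are noetherian, we can fix an integer $t\ge0$ such that $p^t$
kills the $p$-power torsion of all the terms of $\sC_1$ and $\sC_2$.

\begin{lem}\label{ssBanach}
For each $i$, there is an integer $s\ge0$ such that $p^s\,u(H^i(\sC_1))$ is a finitely
generated $W$-submodule of $H^i(\sC_2)$.
\end{lem}

\begin{proof}
The terms of $\sC_{1,K}$ and $\sC_{2,K}$ are Banach spaces, whose unit balls are the
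images of the terms of $\sC_1$ and $\sC_2$. Let $Z\subset\sC_1^i$ be the module of
cocycles; then $Z_K$ is closed in $\sC^i_{1,K}$. By \eqref{fChain}, the map
$H^i(\sC_1)_K\to H^i(\sC_2)_K$ factors through $H^i(\sC^\dagger)\simeq H^i\rig(X/K)$. So
its image is spanned by the classes of $u(z_1),\ldots,u(z_b)$, for some $z_j\in Z$. This
means that the Banach space
\[
\Bigl\{(z,y,a)\in Z_K\times\sC^{i-1}_{2,K}\times K^b\ \Big|\
u(z)=dy+\sum_ja_ju(z_j)\Bigr\}
\]
maps onto $Z_K$. By the open mapping theorem, there is an integer $s'\ge0$ with the
following property: for every $z\in Z$, there exist $y\in\sC_2^{i-1}$ and $a\in W^b$ such
that $p^{s'}u(z)-dy-\sum a_ju(z_j)$ is a torsion element of $\sC_2^i$. For $s=s'+t$, the
class of $p^su(z)$ then lies in the $W$-module generated by the classes of the $u(z_j)$.
\end{proof}

\begin{lem}\label{ssCompact}
Assume that $p\neq2$. For every $s\ge0$, there exist a subcomplex $\sC'\subset\sC$ such
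that the cohomology groups of $\sC/\sC'$ have finite length, and a morphism of complexes
$\beta:\sC'\to\sC_1$ such that $\alpha|_{\sC'}=p^s\beta$.
\end{lem}

\begin{proof}
Let $N=s+t$; we may assume that $N\ge1$. For $h\ge0$, let $\sC(h)$ be the quotient of
$\sC$ obtained by replacing each term $\sPh\otimes\Omega^j$ by
$\bigl(\sP/(p^N\sP+\Jb^{[h-j]})\bigr)\otimes\Omega^j$. Let $\sJ$ be the PD-ideal of the
structure sheaf $\sO$ on the crystalline site of $X$ over $W_N=W/p^NW$. By
\cite[Th.~7.2]{BO78}, $\sC(h)$ computes the cohomology of $\sO/\sJ^{[h]}$.

This cohomology has finite length. Indeed, $\sJ^{[m]}/\sJ^{[m+1]}$ is a module over
$\sO/\sJ$, so its derived direct image on the Zariski site is a complex of
$\sO_X$-modules. By the same theorem, this complex is locally represented by
\[
\bigl(\Jb_N^{[m-\bullet]}/\Jb_N^{[m+1-\bullet]}\bigr)\otimes\Om,
\]
where $\Jb_N$ is the image of $\Jb$ in $\sP/p^N\sP$. The terms are coherent and the
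differentials are $\sO_X$-linear. As $X$ is proper, the hypercohomology is finite
dimensional over $k$.

Let $\sC'$ be the kernel of $\sC\to\sC(h)$. Since $p\ne2$, Lemma \ref{ssFactor} (ii) shows
that $\alpha(\sC')\subset p^N\sC_1$ if $h$ is large enough. For $y\in\sC'$, write
$\alpha(y)=p^Nz$, and set $\beta(y)=p^tz$. The element $z$ is unique up to torsion, so
$\beta(y)$ is well defined. It follows that $\beta$ is $\sigma$-semilinear and commutes
with the differentials, and we have $p^s\beta=\alpha|_{\sC'}$.
\end{proof}

\begin{thm}\label{ssFinite}
Assume that $p\ne2$, and let $X$ be a proper $k$-scheme. For every $i$, the $W$-module
$\varphi(H^i\cris(X/W))$ is finitely generated, and its tensor product with $K$ is
$H^i\rig(X/K)$.
\end{thm}

\begin{proof}
Take $s$ as in Lemma \ref{ssBanach}, and then $\sC'$ and $\beta$ as in Lemma
\ref{ssCompact}. Let $M$ be the image of $H^i(\sC')$ in $H^i(\sC)$. Then
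\[
u\alpha(M)=p^s\,u\beta(H^i(\sC'))\subset p^s\,u(H^i(\sC_1))
\]
is finitely generated. The quotient $H^i(\sC)/M$ embeds in $H^i(\sC/\sC')$, so it has
finite length. Hence $u\alpha(H^i(\sC))$ is finitely generated. By \eqref{fFactor},
$\varphi(H^i(\sC))$ is a quotient of this module. The last assertion is Theorem
\ref{ssMain}.
\end{proof}

\begin{cor}\label{ssTorsion}
Under the same hypotheses, the torsion submodule of $H^i\cris(X/W)$ has a submodule of
finite colength on which $\varphi$ vanishes.
\end{cor}

\begin{proof}
Its image under $\varphi$ is a finitely generated torsion module.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relation with infinitesimal neighbourhoods}\label{sLimit}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We finish by describing what Theorem \ref{ssMain} implies for the constructions of
\cite{Be12}.

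\subsection{}\label{ssNbhd}
Let $X$ be a proper $k$-scheme, embedded as a closed subscheme of a smooth $k$-scheme $V$,
and let $X^{(m)}\subset V$ be as in \eqref{fLimit}. Rigid cohomology does not change under
nilpotent thickenings. So Theorem \ref{ssMain} realizes $H^i\rig(X/K)$ as a direct summand
of each of the spaces $H^i\cris(X^{(m)}/W)_K$.

\begin{prop}\label{ssTransition}
\textup{(i)} For every $m\ge0$, the image of the restriction map
\[
r:H^i\cris(X^{(m+1)}/W)_K\lra H^i\cris(X^{(m)}/W)_K
\]
is exactly $H^i\rig(X/K)$.

\textup{(ii)} Suppose that $X\hookrightarrow V$ is a regular immersion, and let $\sPh^W$
be the completed divided power envelope of $\Ker(W\sO_V\to W\sO_X)$, as in
\cite[Th.~3.10]{Be12}. Then $H^i\rig(X/K)$ is the image of Frobenius on
$H^i(X,\sPh^W\,\widehat{\otimes}_{W\sO_V}W\Om_V)_K$.
\end{prop}

\begin{proof}
The scheme $X^{(m+1)}$ is the inverse image of $X^{(m)}$ under the absolute Frobenius of
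$V$. Let $h:X^{(m+1)}\to X^{(m)}$ be the induced morphism. Locally, it is obtained by
adjoining $p$-th roots of finitely many functions. Pull-back by such a morphism is
bijective on crystalline cohomology tensored with $K$ (\cite{St}, chapter \emph{Crystalline
cohomology}, section \emph{Pulling back along purely inseparable maps}). Since
$r\circ h^*=\varphi$, we get $\Img(r)=\Img(\varphi)$, and (i) follows from Theorem
\ref{ssMain}.

By \cite[Th.~3.10]{Be12}, the cohomology in (ii) is functorially isomorphic to
$H^i\cris(X/W)_K$. So (ii) also follows from Theorem \ref{ssMain}.
\end{proof}

\begin{exa}\label{ssDual}
Let $p$ be odd, and $X=\Spec k[x]/(x^2)\subset\A^1$. The envelope $\sP$ is the free
$W$-module on the elements $e_n=x^n/\lfloor n/2\rfloor!$. We have $de_n=n\,e_{n-1}\,dx$
for $n$ odd, and $de_n=2\,e_{n-1}\,dx$ for $n>0$ even. If $(a_m)$ is a sequence in $K$
tending to $0$, the form $\sum_ma_m\,e_{p^m-1}\,dx$ is therefore exact in
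$\sPh_K\otimes\Om$ if and only if $p^{-m}a_m$ tends to $0$. It follows that
$H^1\cris(X/W)_K$ has infinite dimension. As $H^1\rig(X/K)=0$, the whole of this space is
$\Ker(\varphi)$. So the application of Frobenius in \eqref{fImage} cannot be omitted.
\end{exa}

\begin{rmk}\label{ssLast}
Our results have three limitations. First, Theorem \ref{ssMain} holds for all $p$, but we
have proved Theorem \ref{ssFinite} only for $p\ne2$: the proof of Lemma \ref{ssCompact}
uses that $p^i/i!$ tends to $0$. Second, the integer $s$ of Lemma \ref{ssBanach} is not
effective, so we obtain no bound for the colength in Corollary \ref{ssTorsion}. Third, we
recover all the slopes of rigid cohomology from the Frobenius of crystalline cohomology,
but we do not construct here the filtration by subcomplexes asked for in
\cite[Rem.~6.6]{Be12}.
\end{rmk}

\begin{thebibliography}{CCMT}

\bibitem[Bk90]{Bk90} V.~Berkovich, \emph{Spectral theory and analytic geometry over
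non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Be96]{Be96} P.~Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a
supports propres}, Pr\'epublication IRMAR 96-03, 1996.

\bibitem[Be97]{Be97} P.~Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie
rigide}, Invent. Math. 128 (1997), 329--377.

\bibitem[Be12]{Be12} P.~Berthelot, \emph{Rigid cohomology and de Rham-Witt complexes},
Rend. Semin. Mat. Univ. Padova 128 (2012); arXiv:1205.4702.

\bibitem[BO78]{BO78} P.~Berthelot, A.~Ogus, \emph{Notes on crystalline cohomology},
Princeton Univ. Press, 1978.

\bibitem[BO83]{BO83} P.~Berthelot, A.~Ogus, \emph{$F$-isocrystals and de Rham
cohomology~I}, Invent. Math. 72 (1983), 159--199.

\bibitem[Bh14]{Bh14} B.~Bhatt, \emph{Torsion in the crystalline cohomology of singular
varieties}, Doc. Math. 19 (2014); arXiv:1205.1597.

\bibitem[CCMT]{CCMT} G.~Corti\~nas, J.~Cuntz, R.~Meyer, G.~Tamme, \emph{Weak completions,
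bornologies and rigid cohomology}, J. Geom. Phys. 129 (2018); arXiv:1712.08004.

\bibitem[Cr04]{Cr04} R.~Crew, \emph{Crystalline cohomology of singular varieties}, in
\emph{Geometric aspects of Dwork theory}, de Gruyter, 2004.

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[ELS93]{ELS93} J.-Y.~\'Etesse, B.~Le Stum, \emph{Fonctions $L$ associ\'ees aux
$F$-isocristaux surconvergents~I}, Math. Ann. 296 (1993), 557--576.

\bibitem[GK00]{GK00} E.~Grosse-Kl\"onne, \emph{Rigid analytic spaces with overconvergent
structure sheaf}, J. Reine Angew. Math. 519 (2000), 73--95.

\bibitem[GK02]{GK02} E.~Grosse-Kl\"onne, \emph{Finiteness of de Rham cohomology in rigid
analysis}, Duke Math. J. 113 (2002), 57--91.

\bibitem[HTT]{HTT} R.~Hotta, K.~Takeuchi, T.~Tanisaki, \emph{$D$-modules, perverse
sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

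\bibitem[HL16]{HL16} E.~Hrushovski, F.~Loeser, \emph{Non-archimedean tame topology and
stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem[KS90]{KS90} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren
Math. Wiss. 292, Springer, 1990.

\bibitem[K\"o74]{Ko74} U.~K\"opf, \emph{\"Uber eigentliche Familien algebraischer
Variet\"aten \"uber affinoiden R\"aumen}, Schr. Math. Inst. Univ. M\"unster (2) 7, 1974.

\bibitem[LS11]{LS11} B.~Le Stum, \emph{The overconvergent site}, M\'em. Soc. Math. Fr.
127, 2011.

\bibitem[MW68]{MW68} P.~Monsky, G.~Washnitzer, \emph{Formal cohomology~I}, Ann. of Math.
88 (1968), 181--217.

\bibitem[Og90]{Og90} A.~Ogus, \emph{The convergent topos in characteristic $p$}, in
\emph{The Grothendieck Festschrift III}, Birkh\"auser, 1990, 133--162.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project},
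\texttt{stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
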